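\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{remark}[prop]{Remark}
\newtheorem{example}[prop]{Example}
\numberwithin{equation}{section}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Spr}{\mathrm{Spr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\frb}{\mathfrak{b}}
\newcommand{\frc}{\mathfrak{c}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\caD}{\mathcal{D}}
\newcommand{\caE}{\mathcal{E}}
\newcommand{\caF}{\mathcal{F}}
\newcommand{\caG}{\mathcal{G}}
\newcommand{\caK}{\mathcal{K}}
\newcommand{\caL}{\mathcal{L}}
\newcommand{\caM}{\mathcal{M}}
\newcommand{\caO}{\mathcal{O}}
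\newcommand{\caS}{\mathcal{S}}
\newcommand{\caV}{\mathcal{V}}
\newcommand{\caW}{\mathcal{W}}
\newcommand{\caX}{\mathcal{X}}
\newcommand{\caZ}{\mathcal{Z}}

\begin{document}
\title[components of the moduli of Langlands parameters]
{A note on the unipotent components of the moduli space of Langlands parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every unipotent component of the integral moduli space of Langlands parameters
for $\GL(n)$ has Cohen--Macaulay normalization. We prove this with no
restriction on the monodromy or on the coefficient prime $\ell\ne p$. The same
argument shows that the unipotent coherent Springer complex of $\GL(n)$ is a
maximal Cohen--Macaulay sheaf at every such prime. Following an idea of
Barchini and Trapa, we move both questions to a flag variety.
\end{abstract}

\maketitle

\section{introduction}

This note proves that certain schemes of matrices from the local Langlands
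program become Cohen--Macaulay after normalization. We give the statement first
and its context afterwards. Fix integers $n,q\ge2$ and a Dedekind domain (or
field) $A$ of characteristic zero in which $q$ is invertible. Let $G=\GL(n)$
over $A$, and set
\[
\caM=\{(\Phi,\Sigma)\in G\times G \mid \Phi\Sigma\Phi^{-1}=\Sigma^q\}.
\]
For a partition $\lambda$ of $n$, let $X_\lambda$ be the reduced closure of the
locus in the generic fiber where $\Sigma$ is unipotent of Jordan type
$\lambda$. This is an irreducible component of $\caM$. In general it is neither
normal nor Cohen--Macaulay (Example \ref{e:gl3}). Write $\widetilde X_\lambda$
for its normalization. We show that
\begin{equation}\label{e:intro-cm}
\text{$\widetilde X_\lambda$ is Cohen--Macaulay, with geometrically integral
fibers over $A$.}
\end{equation}
Next let $B$ be a Borel subgroup with unipotent radical $B_u$. Impose the same
equation on $B\times B_u$, in the derived sense, and induce from $B$ to $G$. The
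direct image on $\caM$ of the structure sheaf is the unipotent coherent Springer
complex $\caS$. We show that
\begin{equation}\label{e:intro-spr}
\text{$\caS$ is a self-dual maximal Cohen--Macaulay sheaf, flat over $A$.}
\end{equation}
Both assertions are proved in Theorem \ref{t:main}. Corollary \ref{c:types}
treats further components, and Remark \ref{r:limits} says what is left open.

The method comes from Barchini and Trapa \cite{BT}. They map a space of $p$-adic
parameters into a flag variety by an ordered product of exponentials. Orbits are
matched with orbits whose closures are images of towers of $\mathbb P^1$-bundles,
and a local product structure carries intersection cohomology from one side to
the other. We use this device for coherent cohomology. To handle all $\Phi$ at
once we take the flag variety of the loop group, and the map
\begin{equation}\label{e:intro-e}
\epsilon(N)=(1-z^{-1}N)\cdot zA[[z]]^n,\qquad N=\Sigma-1 .
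\end{equation}
This is Lusztig's embedding of the nilpotent cone \cite{Lu}. On the span of the
negative simple root spaces, $1-z^{-1}N$ is the product of exponentials used in
\cite{BT}, for a suitable order. The group $\GL(n,A[[z]])$ takes the place of
their symmetric subgroup.

Statements \eqref{e:intro-cm} and \eqref{e:intro-spr} reduce to the vanishing of
$R^j\pi_*\Omega^i(\log)$ for $j>i$, for certain proper maps $\pi$. This is not
the range of the usual vanishing theorems. On a tower in the flag variety,
however, the logarithmic tangent and cotangent bundles differ only by bundles
pulled back along $\pi$ (Proposition \ref{p:two}). That turns the range $j>i$
into the Akizuki--Nakano range $i+j>\dim$.

When $q$ is the order of the residue field of a $p$-adic field and
$A=\mathbb Z_\ell$, the scheme $\caM$ is the moduli space of tame Langlands
parameters \cite{DHKM}. Its completed local rings are the local Galois
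deformation rings that enter automorphy lifting theorems. Passing to
$X_\lambda$ fixes the monodromy. Although $\caM$ is a complete intersection, the
singularities of its components have been understood in few cases. Shotton
found equations for $n=2$ \cite{Sh}. Funck showed that $X_{(n)}$ is smooth when
$\ell$ is banal \cite{Fu}. Funck and Shotton proved that $X_{(3)}$ itself is
Cohen--Macaulay when $\ell>3$ and $q\equiv1\bmod\ell$ \cite{FS}. Statement
\eqref{e:intro-cm} covers every $n$, $\lambda$, $q$ and $\ell$.

That $\caS$ is a sheaf was conjectured in characteristic zero in
\cite{He,BCHN}, and with integral coefficients by Zhu \cite[Section 4]{Zh}. In
characteristic zero it was proved for all groups by Propp \cite{Pr}, after work
of Ginzburg \cite{Gi} on the analog with $q=1$. See also \cite{Zh2}, which
allows modular coefficients when $\ell$ is not small. To our knowledge,
\eqref{e:intro-spr} is the first result in arbitrary rank that includes every
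$\ell\neq p$.

The closest model for our argument is the theorem of Bezrukavnikov and Riche
\cite{BR} that the components of $\tilde\frg\times_\frg\tilde\frg$ are
Cohen--Macaulay, for $\frg$ of finite type in zero or large characteristic.
Their normality was proved in \cite{BHS} by an analysis in codimension one, like
ours in Section \ref{ss:codim}. The idea of controlling such Koszul complexes by
Hodge-theoretic vanishing is Ginzburg's \cite{Gi}. For small primes we rely on
Petrov's decomposition of the de Rham complex of a Frobenius split variety
\cite{Pe}.

\section{matching of orbits}\label{s:orbits}

Put $L_0=A[[z]]^n$ and $\frg=\mathfrak{gl}(n)$. Fix an integer $M$, as large as
needed below. Let $\Gr$ be the projective $A$-scheme of $z$-stable submodules
$z^ML_0\subset L\subset L_0$ with $L_0/L$ locally free of rank $n$. Dimensions
of $A$-schemes are relative dimensions.

Let $P=\GL(n,A[z]/z^M)$, viewed as a group scheme containing $G$. Let $H$ be its
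semidirect product with the group of substitutions $z\mapsto a_1z+a_2z^2+\cdots$
modulo $z^M$, with $a_1$ a unit. Let $f\in H$ be the substitution
$f(z)=(1+z)^q-1$. Write $T\subset G$ for the diagonal torus, and
$\widehat T\subset H$ for its product with the linear substitutions.

The group $H$ acts on $\Gr$. The orbits $Q_\mu$ of $P$ are indexed by the type
$\mu$ of the module $L_0/L$, and each contains a point fixed by $f$. They are
smooth over $A$, with smooth connected stabilizers. A point $L\in Q_\mu$
determines a partial flag in $L_0/zL_0$, formed by the images of the
$z^{-j}L\cap L_0$. The stabilizer of $L$ maps onto the parabolic subgroup of $G$
that preserves this flag.

Let $U\subset\Gr$ be the open set where $L_0=A^n\oplus L$. Let
$\caM^u\subset\caM$ be defined by $N^M=0$, where $N=\Sigma-1$, and put
\[
\caM^\sharp=\{(h,L)\in Pf\times U\mid hL=L\}.
\]
The characteristic polynomial of $h$ on $L_0/zL_0$ defines a map from $Pf$ to
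$\bbS=T/S_n$. This map is flat, with Cohen--Macaulay fibers.

\begin{prop}\label{p:slice}
\begin{enumerate}
\item[(a)] The map $\epsilon(N)=(z-N)L_0$ identifies the closed subscheme
$\{N^M=0\}$ of $\frg$ with $U$. It carries the matrices of type $\mu$ onto
$Q_\mu\cap U$.
\item[(b)] The scheme $\caM^\sharp$ is an open subscheme of
$\caM^u\times\mathbb A^{(M-1)n^2}$. It contains $\caM^u\times\{0\}$ as the locus
where $h\in Gf$.
\item[(c)] The fibers of $\caM^\sharp\to\bbS$ have dimension $\dim P-n$. The
fibers of $\caM^u$ over $A$ have dimension $n^2$.
\end{enumerate}
\end{prop}

\begin{proof}
If $N^M=0$, division by $z-N$ gives $L_0=A^n\oplus\epsilon(N)$, and $z$ acts on
the quotient as $N$. Conversely, for $L\in U$ let $N$ be the action of $z$ on
$L_0/L=A^n$. Then $\epsilon(N)\subset L$, and both are complements to $A^n$. This
proves (a).

An element $h\in Pf$ is determined by its restriction to $A^n$. Given $N$, this
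is uniquely of the form $\Phi+(z-N)\Psi(z)$ with $\deg\Psi<M-1$. Modulo
$\epsilon(N)$, the map $h$ sends $(z-N)v$ to $(f(N)\Phi-\Phi N)v$. So $h$
preserves $\epsilon(N)$ exactly when $\Phi N=f(N)\Phi$, and it then induces the
automorphism $\Phi$ of the quotient. The only condition on $\Psi$ is that
$\Phi-N\Psi(0)$ be invertible. This proves (b).

On a parabolic subgroup of $G$, the fibers of the characteristic polynomial have
codimension $n$. Applying this to each of the finitely many $Q_\mu$ gives the
first part of (c). The second follows from (b).
\end{proof}

A \emph{chain} is a family of lattices $\Lambda_j\supset\Lambda_{j+1}$ in
$A((z))^n$, for $j\in\mathbb Z$, with quotients of rank one and
$\Lambda_{j+n}=z\Lambda_j$. Chains form the affine flag variety $\Fl$. The
simple reflections of the affine Weyl group are indexed by $\mathbb Z/n$, and
those with nonzero index generate $S_n$. Fix a $\widehat T$-stable chain
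$\Lambda^{\rm st}$ with $\Lambda^{\rm st}_0=L_0$.

\begin{defn}\label{d:tower}
Let $\bs=(j_1,\dots,j_r)$ be a word in $\mathbb Z/n$. Let $\caX^\bs$ be the
scheme of sequences of chains $\Lambda^0=\Lambda^{\rm st},\Lambda^1,\dots,
\Lambda^r$ in which $\Lambda^{i-1}$ and $\Lambda^i$ agree at all indices not
congruent to $j_i$. Let $\pi:\caX^\bs\to\Fl$ be the last chain. Taking $j=j_i$,
put
\[
V_i=\Lambda^i_{j-1}/\Lambda^i_{j+1},\qquad
I_i=\Lambda^{i-1}_j/\Lambda^i_{j+1},\qquad I_i'=\Lambda^i_j/\Lambda^i_{j+1}.
\]
The $i$th step is the choice of the line $I'_i$ in the plane $V_i$. Let $D_i$ be
the divisor $I_i'=I_i$, and $D=\sum D_i$. We call $\caX^\bs\setminus D$ the
\emph{open cell}.

A \emph{marking} of $\bs$ is a set of consecutive positions, possibly empty,
whose letters form a reduced word. We write $E$ for the sum of the marked $D_i$.
\end{defn}

These are the Bott--Samelson towers; see \cite{Fa} for their properties over
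$\mathbb Z$. The divisor $D$ has simple normal crossings, and $D_i$ is the tower
for the word with its $i$th letter deleted.

\begin{defn}\label{d:Y}
We define two kinds of smooth projective $H$-schemes $Y$. Each has an $H$-stable
divisor $E$ and an equivariant map $\pi:Y\to\Gr$.
\begin{enumerate}
\item[(a)] The chains with $\Lambda_n\in Q_\lambda$ correspond to a double coset
of $S_n$. Let $w$ be its shortest element, and $\mathbf w$ a reduced word for
$w$, of length $r$. Define $Y_\lambda$ in the same way as $\caX^{\mathbf w}$,
except that $\Lambda^0$ may be any chain with $\Lambda^0_0=L_0$. Put
$\pi=\Lambda^r_n$ and $E=\sum D_i$.
\item[(b)] Let $Y_\Spr$ be the scheme of sequences $L_0\supset L_1\supset\dots
\supset L_n$, with quotients of rank one killed by $z$. Put $\pi=L_n$ and $E=0$.
\end{enumerate}
\end{defn}

By Proposition \ref{p:slice}(a), the part of $Y_\Spr$ over $U$ is the Springer
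resolution. This compactification is well known; see \cite{Ka} for its history
and its relation to Bott--Samelson towers.

\begin{lemma}\label{l:Y}
The complement of $E$ in $Y_\lambda$ is $\pi^{-1}(Q_\lambda)$. It is a single
$P$-orbit, with smooth orbit map. Its fiber over $L\in Q_\lambda$ is the variety
of complete flags in $L_0/zL_0$ that refine the partial flag of $L$.
\end{lemma}

\begin{proof}
A proper subword of $\mathbf w$ is too short to represent an element of
$S_nwS_n$. This gives the first assertion. For fixed $\Lambda^0$, the complement
of $E$ is the Schubert cell of $w$, which gives the second. Since $w$ is
shortest in $wS_n$, this cell embeds in $\Gr$. So $\Lambda^0$ identifies the
fiber over $L$ with an orbit of the parabolic subgroup attached to $L$ on the
flag variety of $L_0/zL_0$. The fiber is projective, so it is the closed orbit.
\end{proof}

\begin{lemma}\label{l:cells}
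For either kind of $Y$, let $Y^+$ be the scheme of pairs $(y,\Lambda')$ with
$\Lambda'_n=\pi(y)$. Then $Y^+\setminus E$ is a finite disjoint union of locally
closed pieces of the following form. There are a marked word $\bs$ and a
$\widehat T$-equivariant map $\caX^\bs\to Y^+$ over $\Fl$, under which the
preimage of $E$ is $E$, and which maps the open cell isomorphically onto the
piece.
\end{lemma}

\begin{proof}
For $Y_\lambda$, fix the relative positions $v,v'\in S_n$ of
$(\Lambda^{\rm st},\Lambda^0)$ and $(\Lambda^r,\Lambda')$. Concatenate reduced
words for $v$, $w$ and $v'$, and mark the middle one, which is $\mathbf w$.

For $Y_\Spr$, we use the empty marking and build the word in $n$ stages, starting
from $\Lambda^{\rm st}$. Suppose the current chain has $\Lambda_i=L_i$. There is
a unique $0\le c<n$ such that $L_{i+1}$ contains $\Lambda_{i+c+1}$ but not
$\Lambda_{i+c}$. The hyperplanes $L_{i+1}$ with given $c$ are parametrized by the
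open cell of the word $(i+c,\dots,i+1)$. The new chain has $L_{i+1}\cap
\Lambda_{j-1}$ in place of $\Lambda_j$ for $i<j\le i+c$. After the last stage,
append a reduced word for the position of $\Lambda'$ relative to the current
chain.
\end{proof}

\begin{example}\label{e:gl3}
Let $n=3$ and $A=\mathbb C$, and work near $\Phi=\mathrm{diag}(q^2,q,1)$,
$\Sigma=1$. After diagonalizing $\Phi$, we have $\log\Sigma=xE_{12}+yE_{23}$. Up
to a smooth factor, $\caM$ is defined by
\[
ax=by=0,\qquad a=\Phi_1/\Phi_2-q,\quad b=\Phi_2/\Phi_3-q .
\]
There are four smooth branches. They correspond to the subsets of the simple
roots, as do the torus orbits in \cite{BT}. The component $X_{(2,1)}$ is the
union of $\{a=y=0\}$ and $\{x=b=0\}$. These meet in codimension two, so
$X_{(2,1)}$ is neither normal nor Cohen--Macaulay. That this component is
singular was observed by Bellovin \cite{Be}.
\end{example}

\section{vanishing on towers}\label{s:van}

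In this section all schemes are base changed to an algebraically closed field
$k$ of any characteristic. Our goal is Corollary \ref{c:van}. We write $\Theta$
for the dual of $\Omega^1(\log D)$.

\subsection{Preliminaries}

\begin{lemma}\label{l:AN}
Let $Z$ be a smooth projective variety of dimension $m$, with a simple normal
crossings divisor $D$. If $k$ has characteristic $\ell>0$, assume that $Z$ is
Frobenius split. Let $\caL$ be a line bundle such that $\caL+\Delta$ is ample,
for some $\mathbb Q$-divisor $\Delta$ supported on $D$ with coefficients in
$[0,1)$. Then
\[
H^j(Z,\Omega^i(\log D)\otimes\caL)=0\qquad\text{for } i+j>m.
\]
\end{lemma}

\begin{proof}
In characteristic zero this is the vanishing theorem of \cite{AMPW}. In
characteristic $\ell$ we combine Hara's argument \cite{Ha} with a logarithmic
form of \cite[Theorem 1.1]{Pe}. Logarithmic decompositions are also studied in
\cite{IY}. We give a proof with differential operators, a method that \cite{Pe}
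credits to Vologodsky.

Write $\caO=\caO_Z$, and $\caO'$ for the subsheaf of $\ell$th powers. For an
integral divisor $0\le C\le(\ell-1)D$, the inclusion
$\Omega^\bullet(\log D)\subset\Omega^\bullet(\log D)(C)$ is a quasi-isomorphism
\cite[Lemma 3.3]{Ha}. Call this object of $D(\caO')$ simply $K$. By the Cartier
isomorphism, its cohomology sheaves are the Frobenius twists of the
$\Omega^i(\log D)$. We claim that $K$ is \emph{decomposable}, that is, the sum of
its shifted cohomology sheaves.

Let $\caD$ be the enveloping algebra of the Lie algebroid $\Theta$. The elements
$\theta^\ell-\theta^{[\ell]}$ are central. Together with $\caO$ they generate a
commutative subalgebra $\mathcal A=\mathrm{Sym}(F^*\Theta)$, over which $\caD$ is
locally free as a right module. The complex $\Omega^\bullet(\log D)\otimes\caD$
resolves the right module $\omega_Z(D)[-m]$, on which $F^*\Theta$ acts by zero.
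Apply $\otimes^L_{\mathcal A}\caO$, and put $\bar\caD=\caD\otimes_{\mathcal A}
\caO$. The Koszul resolution of $\caO$ shows that
$\Omega^\bullet(\log D)\otimes\bar\caD$ is decomposable as a complex of right
$\caO$-modules.

Let $\caG=\caO((\ell-1)D)$ and $\caG^\vee=\mathcal Hom_{\caO'}(\caG,\caO')$. The
latter is an invertible $\caO$-module. The action map
$\bar\caD\to\caG\otimes_{\caO'}\caG^\vee$ induces a quasi-isomorphism of de Rham
complexes. This can be checked one \'etale coordinate $x$ at a time. If $x=0$ is
not a component of $D$, the map is an isomorphism. Otherwise
$\theta=x\partial_x$ acts semisimply on both sides, and only its kernel
contributes. On the left the kernel is $(1-\theta^{\ell-1})\caO$, and on the
right it is $1\otimes\caG^\vee$. The operator $1-\theta^{\ell-1}$ extracts the
coefficient of $x^0$ in the basis $x^{1-\ell},\dots,x^0$ of $\caG$. This
functional generates $\caG^\vee$, as required.

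So $K\otimes_{\caO'}\caG^\vee$ is decomposable, and hence so is
$K\otimes_{\caO'}\caO$. A Frobenius splitting makes $K$ a direct summand of the
latter. This proves the claim.

Now put $\caL_e=\caL^{\ell^e}(\lfloor\ell^e\Delta\rfloor)$. Then
$\caL_{e+1}=\caL_e^\ell(C)$ with $0\le C\le(\ell-1)D$. The claim and the
projection formula give
\[
\bigoplus_{i+j=s}H^j(\Omega^i(\log D)\otimes\caL_e)\simeq
\mathbb H^s(\Omega^\bullet(\log D)\otimes\caL_{e+1}).
\]
So the vanishing for $\caL_{e+1}$ implies it for $\caL_e$. It holds for large $e$
by Serre's theorem.
\end{proof}

\subsection{Tangent and cotangent bundles}

On $\caX^\bs$, let $\frb_a$ be the sheaf of elements of $\frg((z))$ that
preserve every member of $\Lambda^a$. After dividing by $z^{e}\frg[[z]]$ for a
large $e$, these are vector bundles of finite rank. Note that $\frb_0$ is
trivial and $\frb_r$ is pulled back along $\pi$.

\begin{prop}\label{p:two}
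There are a vector bundle $\caE$ on $\caX^\bs$ and $\widehat T$-equivariant exact
sequences
\[
0\to\frb_r\to\caE\to\Theta\to0,\qquad
0\to\frb_0\to\caE\to\Omega^1(\log D)\to0 .
\]
\end{prop}

\begin{proof}
Let $\frc_i\subset\frb_{i-1}$ consist of the elements that act on $V_i$ as a
scalar plus a map $V_i/I_i\to I_i'$. It is a subbundle of corank one in both
$\frb_{i-1}$ and $\frb_i$. Define $\caE$ as the quotient of
$\bigoplus_{a=0}^r\frb_a$ obtained by identifying these two copies of $\frc_i$,
for every $i$. The relations are triangular. Hence $\frb_0$ and $\frb_r$ are
subbundles of $\caE$, and the quotients $\caE/\frb_r$ and $\caE/\frb_0$ are
filtered by the line bundles $\frb_{i-1}/\frc_i$ and $\frb_i/\frc_i$,
respectively. These quotients are unaffected by the truncation, so we ignore it.

Send $\xi\in\frb_a$ to the vector field that fixes $\Lambda^0,\dots,\Lambda^a$
and moves the later chains by $\xi$. It is tangent to every $D_i$. The map
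respects the relations and kills $\frb_r$. On graded pieces it sends
$\frb_{i-1}/\frc_i$ to the vector fields on $\mathbb P(V_i)$ vanishing at $I_i$.
It is onto there, since the stabilizer of $I_i$ generates that sheaf. So
$\caE/\frb_r\simeq\Theta$.

It remains to pair $\caE/\frb_r$ perfectly with $\caE/\frb_0$. Let $(\xi,\eta)$
be the constant term of $\mathrm{tr}(\xi\eta)$. For $\xi\in\frb_a$, let
$[\xi]_a\in\caO^{\mathbb Z/n}$ list its eigenvalues on the successive quotients
of $\Lambda^a$. Let $\sigma_i$ exchange the two entries that belong to $V_i$.
Then
\begin{equation}\label{e:rules}
(\xi,\eta)=[\xi]_a\cdot[\eta]_a\quad(\xi,\eta\in\frb_a),\qquad
[\gamma]_i=\sigma_i[\gamma]_{i-1}\quad(\gamma\in\frc_i).
\end{equation}
For $\xi\in\frb_a$ and $\eta\in\frb_b$, set
\[
\langle\xi,\eta\rangle=
\begin{cases}
(\xi,\eta)-(\sigma_b\cdots\sigma_{a+1}[\xi]_a)\cdot[\eta]_b&\text{if }a\le b,\\
0&\text{if }a\ge b.
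\end{cases}
\]
The two formulas agree for $a=b$ by the first rule in \eqref{e:rules}. By the
second rule, the pairing respects the relations in each variable. It vanishes if
$a=r$ or $b=0$. So it descends to $\caE/\frb_r\times\caE/\frb_0$, where it is
triangular.

We check that the diagonal entry on $\frb_{i-1}/\frc_i\times\frb_i/\frc_i$ is
nowhere zero. It depends only on the action on $V_i$. Where $I_i=I_i'$, take
$\xi=\eta$ to be a projector onto $I_i$; the value is $1$. Elsewhere take $\xi$
and $\eta$ nilpotent with images $I_i$ and $I_i'$; the value is
$\mathrm{tr}(\xi\eta)\neq0$.
\end{proof}

\subsection{Fixed points}

Fix $t\in\widehat T(k)$. Since $t$ is semisimple, its fixed locus in a smooth
variety is smooth.

\begin{lemma}\label{l:Z}
Exactly one component $Z$ of $(\caX^\bs)^t$ meets the open cell. It is a tower of
$\mathbb P^1$-bundles, whose distinguished sections give the nonempty divisors
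$D_i\cap Z$. Each of these divisors is the analogous component for the word with
its $i$th letter deleted. The line bundle $\det\Theta_Z$ is globally generated
and is pulled back from $\pi(Z)$. In positive characteristic, $Z$ is Frobenius
split.
\end{lemma}

\begin{proof}
Build $Z$ one step at a time. Over the connected variety already built, the
eigenvalues of $t$ on $V_i$ are constant. If they are equal, the whole
$\mathbb P^1$-bundle is fixed, and we call the step \emph{free}. Otherwise the
fixed locus consists of $D_i$ and a disjoint section, and we take the latter.
This proves the first three assertions. It also shows that $\det\Theta_Z$ is the
product of the $I_i\otimes(I_i')^{-1}$ over the free steps.

For a $t$-stable chain $\Lambda$, let $a_j$ be the eigenvalue of $t$ on
$\Lambda_j/\Lambda_{j+1}$. Let $\Lambda_j[a]$ be the $a$-eigenspace of
$\Lambda_j/z^eL_0$, for $e$ large. On $Z$, consider
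\[
\rho(\Lambda)=\bigotimes_{j\in\mathbb Z/n}\det(\Lambda_j[a_j])^{-1}.
\]
Multiplication by $z$ shows that the $j$th factor depends only on $j$ modulo $n$,
up to isomorphism. A free step multiplies $\rho$ by $I_i\otimes(I_i')^{-1}$. Any
other step, say with letter $j$, exchanges the factors indexed by $j-1$ and $j$.
Indeed, both before and after it, these are given by $\Lambda_{j-1}[a]$ and
$\Lambda_{j-1}[b]$, where $a\ne b$ are the eigenvalues on $V_i$. Therefore
$\det\Theta_Z=\rho(\Lambda^r)$. This is pulled back from $\pi(Z)$. It is
globally generated because each $\Lambda_j[a]$ is a subbundle of a trivial
bundle.

The $\dim Z$ nonempty divisors $D_i\cap Z$ meet transversally in one point. Since
$\omega_Z^{-1}=\det\Theta_Z\otimes\caO(D)$, there is an anticanonical divisor
consisting of them and an effective divisor that avoids this point. The
criterion of Mehta and Ramanathan \cite[Proposition 1.3.11]{BK} says that such a
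variety is Frobenius split.
\end{proof}

\begin{lemma}\label{l:ample}
Let $\bs$ be marked. There are $\pi$-ample divisors $C^+$ and $C^-$ on
$\caX^\bs$, supported on $D$, with the following signs. Every coefficient of
$C^+$ is positive. The coefficients of $C^-$ are negative at marked positions
and positive at all others.
\end{lemma}

\begin{proof}
In a tower of $\mathbb P^1$-bundles with sections, a combination of the sections
with rapidly decreasing positive coefficients is ample over the base. This gives
$C^+$. Let the marked positions be $a<i\le b$. The same remark gives a nef
divisor $C'$ with positive coefficients exactly for $i\le a$. Read backwards,
the chains $\Lambda^b,\dots,\Lambda^r$ form a tower over $\Fl$. So there is a
$\pi$-nef divisor $C''$ with positive coefficients exactly for $i>b$. All other
coefficients of $C'$ and $C''$ are zero.

Let $\varpi_j$ be the affine fundamental weights. For $\mu=\sum\mu_j\varpi_j$,
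put $\caL_i(\mu)=\bigotimes_j\det(\Lambda^i_j/z^eL_0)^{-\mu_j}$. Since
$\caO(D_i)=\mathcal Hom(I_i',V_i/I_i)$, we have
\[
\caL_i(\mu)=\caL_{i-1}(s_{j_i}\mu)\otimes\caO(\mu_{j_i}D_i).
\]
Define weights $\mu^0,\dots,\mu^r$ by $\mu^b=\sum\varpi_j$ and
$\mu^{i-1}=s_{j_i}\mu^i$. The divisor $C^0=\sum_i\mu^i_{j_i}D_i$ represents
$\caL_r(\mu^r)$, which is pulled back along $\pi$. For $a<i\le b$ its coefficient
is the height of $s_{j_b}\cdots s_{j_{i+1}}\alpha_{j_i}^\vee$. This is positive
because the marked word is reduced. Take $C^-=C^+-uC^0+v(C'+C'')$ with
$v\gg u\gg0$.
\end{proof}

\begin{prop}\label{p:van}
Let $\bs$ be marked, and let $Z$ be as in Lemma \ref{l:Z}. Let $\caL$ be $\caO$
or $\caO(-E)$, and let $D'$ be a reduced divisor with $E\le D'\le D$. Then
\[
R^j\pi_*(\Omega^i_Z(\log D')\otimes\caL)=0\qquad\text{for }j>i.
\]
\end{prop}

\begin{proof}
First let $D'=D$. Call a vector bundle $\caV$ on $Z$ \emph{good} if
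$R^j\pi_*(\wedge^i\caV\otimes\caL)=0$ whenever $j>i$. With $m=\dim Z$, we have
$\wedge^i\Theta_Z=\Omega_Z^{m-i}(\log D)\otimes\det\Theta_Z$. Twist
$\caL\otimes\det\Theta_Z$ by the pullback of a sufficiently ample bundle on
$\pi(Z)$, and apply Lemma \ref{l:AN}. By Lemmas \ref{l:Z} and \ref{l:ample}, its
hypotheses hold with $\Delta=\delta C^+$ or $\Delta=E+\delta C^-$, for small
rational $\delta>0$. The Leray spectral sequence and Serre's theorems show that
$\Theta_Z$ is good.

Suppose that $\caV\subset\caV'$ and that $\caV'/\caV$ is a vector bundle pulled
back along $\pi$. Then $\caV$ is good if and only if $\caV'$ is. Indeed,
$\wedge^i\caV'/\wedge^i\caV$ is filtered by the bundles
$\wedge^{i'}\caV\otimes\wedge^{i-i'}(\caV'/\caV)$ with $i'<i$. By induction on
$i$, these contribute no direct images in degrees $\ge i$. So the direct images
for $\wedge^i\caV$ and $\wedge^i\caV'$ agree in degrees $>i$.

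Restrict the sequences of Proposition \ref{p:two} to $Z$, take $t$-invariants,
and dualize. This exhibits both $\Theta_Z$ and $\Omega^1_Z(\log D)$ as
subbundles of $(\caE^t)^*$ with quotients pulled back along $\pi$. So
$\Omega^1_Z(\log D)$ is good.

In general, choose $D_a$ not in $D'$. If it misses $Z$, adding it to $D'$ changes
nothing. Otherwise use the residue sequence
\[
0\to\Omega_Z^i(\log D')\to\Omega_Z^i(\log (D'+D_a))\to
\Omega^{i-1}_{D_a\cap Z}(\log D')\to0,
\]
twisted by $\caL$. Deleting an unmarked letter leaves a marked word. So the
result follows by induction on $r$ and descending induction on $D'$.
\end{proof}

\begin{cor}\label{c:van}
Let $Y$ be as in Definition \ref{d:Y}, and let $Y'$ be a component of $Y^t$ not
contained in $E$. Let $\caL$ be $\caO$ or $\caO(-E)$. Then
$R^j\pi_*(\Omega^i_{Y'}(\log E)\otimes\caL)=0$ for $j>i$.
\end{cor}

\begin{proof}
Choose a component $Y''$ of $(Y^+)^t$ over $Y'$. Locally on $\pi(Y')$, the map
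$Y''\to\Fl$ is the product of $Y'\to\pi(Y')$ with the identity of a product of
flag varieties. Forms on $Y'$ give a direct summand of forms on the product. So
it suffices to prove the vanishing for $Y''\to\Fl$.

One of the pieces in Lemma \ref{l:cells} meets $Y''$ in a dense open set. By
Lemma \ref{l:Z}, we get a projective birational map $g:Z\to Y''$ over $\Fl$,
with $g^{-1}(E)=E$ as sets. Pullback gives maps
\[
\Omega^i(\log E)\to Rg_*\Omega^i(\log E),\qquad
\Omega^i(\log E)(-E)\to Rg_*\bigl(\Omega^i(\log E)(-E)\bigr).
\]
The Grothendieck dual of either one, in complementary degree, is a left inverse
to the other. This is because the composite is an endomorphism of a vector
bundle that is the identity on a dense open set. Now apply Proposition
\ref{p:van} with $D'=E$.
\end{proof}

\section{matching of singularities}\label{s:sing}

We return to the base $A$. We first turn Corollary \ref{c:van} into a
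Cohen--Macaulay sheaf, and then identify that sheaf.

\subsection{Logarithmic fixed loci}

Let $Y$ be as in Definition \ref{d:Y}, of dimension $m$. Let $Y^{[2]}$ be its
logarithmic self-product \cite{KS}. A point of $Y^{[2]}$ is a pair $(y,y')$
together with isomorphisms $\caO(D_i)_y\simeq\caO(D_i)_{y'}$ that preserve the
canonical sections, one for each component $D_i$ of $E$. Locally one adjoins
units $u_i$ with $x_i'=u_ix_i$, where $x_i$ is an equation for $D_i$. The
diagonal $Y\subset Y^{[2]}$ is a regular immersion with conormal bundle
$\Omega^1(\log E)$.

The action defines a map $H\times Y\to Y^{[2]}$ lifting $(h,y)\mapsto(y,hy)$. Let
$\caK$ be the derived pullback of the structure sheaf of the diagonal. It is a
commutative algebra in the derived category, and is locally a Koszul complex on
$m$ equations. The formula for the dual of a regular immersion gives
\begin{equation}\label{e:dual}
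R\mathcal Hom(\caK,\omega_Y)[m]\simeq\caK(-E).
\end{equation}

\begin{prop}\label{p:cm}
Let $\Gamma$ be $Gf$ or $Pf$. Restrict $\caK$ to $\Gamma\times\pi^{-1}(U)$, and
let $\caF$ be its derived direct image on $\Gamma\times\frg$, using
$\epsilon^{-1}$. Then $\caF$ is a Cohen--Macaulay sheaf of pure codimension
$n^2$, flat over $A$. If $\Gamma=Pf$, it is flat over $\bbS$.
\end{prop}

\begin{proof}
We claim that the direct images of $\caK$ and $\caK(-E)$ on $H\times\Gr$ have no
cohomology in positive degrees. Suppose one of them has top cohomology in degree
$s>0$. The support of that sheaf has closed image in $H$, as $\Gr$ is
projective. By base change and Nakayama's lemma, a geometric point $h$ lies in
this image exactly when the complex $\caK_h$ (or its twist) has
$R^s\pi_*\ne0$. So the image is stable under conjugation. Conjugation by linear
substitutions contracts $H$ onto $G\times\mathbb G_m$. Hence the image contains
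a geometric point $t$ of $\widehat T$.

Near a fixed point of $t$, choose coordinates $x_i$ that are eigenvectors, with
eigenvalues $c_i$, and that include the equations of $E$. Then $\caK_t$ is the
Koszul complex on the $c_i-1$ for the equations of $E$, and the $(c_i-1)x_i$ for
the other coordinates. So $\caK_t$ is supported on the components $Y'$ of $Y^t$
not contained in $E$. By the excess intersection formula, its cohomology there in
degree $-i$ is $\Omega^i_{Y'}(\log E)$. Corollary \ref{c:van} now gives a
contradiction, and the claim follows.

By the claim and derived restriction to $\Gamma$, the complex $\caF$ lies in
degrees $\le0$. By \eqref{e:dual} and Grothendieck duality, so does
$R\mathcal Hom(\caF,\caO)[n^2]$. Therefore $\caF$ is locally a complex of finite
free modules in degrees $[-n^2,0]$.

Its cohomology is supported on $\caM^u$ or on $\caM^\sharp$. By Proposition
\ref{p:slice}(c), this support has codimension at least $n^2$, and the same
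holds in every fiber over $A$. On a Cohen--Macaulay scheme, a free complex of
length $n^2$ that is exact outside codimension $n^2$ is a resolution. This is the
acyclicity lemma of \cite{PS}. So $\caF$ is a sheaf of projective dimension at
most $n^2$, hence Cohen--Macaulay of pure codimension $n^2$. The complex remains
a resolution on each fiber over $A$, which gives flatness. If $\Gamma=Pf$, the
same argument applies to the fibers over $\bbS$.
\end{proof}

\subsection{Codimension one}\label{ss:codim}

Take $Y=Y_\lambda$ and $\Gamma=Pf$. Then $\caF$ is a finite commutative algebra.
Put $\caW=\Spec\caF$. It is Cohen--Macaulay and flat over $\bbS$. Let
$\caZ\subset Pf\times\pi^{-1}(U)$ be the scheme-theoretic preimage of the
diagonal.

We write down the equations of $\caZ$ step by step. The first condition is that
$h$ fix $\Lambda^0$. This defines a smooth scheme of dimension $\dim P$. On it,
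the eigenvalues $\chi_j$ of $h$ on $\Lambda^0_j/\Lambda^0_{j+1}$ satisfy
$\chi_{j+n}=q\chi_j$, and they define a smooth map
$\chi=(\chi_0,\dots,\chi_{n-1})$ to $T$.

At step $i$, choose a local basis $e_1,e_2$ of $V_i$ with $e_1\in I_i$. Then $h$
acts by a matrix $\left(\begin{smallmatrix}a&b\\0&d\end{smallmatrix}\right)$. If
$I_i'$ is spanned by $e_1+xe_2$, then $h$ sends $x$ to $dx/(a+bx)$. The new
equation is therefore
\begin{equation}\label{e:step}
bx=d-a,
\end{equation}
read homogeneously at $x=\infty$. It forces $h$ to act on $I_i'$ by $d$, so each
step exchanges two eigenvalues. It follows that
$a/d=\beta_i(\chi,q)^{\pm1}$, where
$\beta_i=s_{j_1}\cdots s_{j_{i-1}}\alpha_{j_i}$ is the $i$th inversion root of
$w$.

Let $T_i\subset T$ be the divisor $\beta_i(\chi,q)=1$. It has the form
$\chi_u=q^c\chi_v$ with $u\neq v$, so it is irreducible and smooth over $A$. The
$\beta_i$ are distinct positive real roots, and $q$ is not a root of unity.
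Hence the $T_i$ are distinct. Since $w$ is shortest in $S_nw$, no $\beta_i$ is a
root of $G$. So no $T_i$ has the form $\chi_u=\chi_v$.

Let $\bbS^1\subset\bbS$ be the complement of the images of the $T_i\cap T_j$,
for $i\ne j$. It contains all points of codimension at most one.

\begin{lemma}\label{l:normal}
Over $\bbS^1$, the scheme $\caZ$ is smooth over $A$ of dimension $\dim P$. The
scheme $\caW$ is normal.
\end{lemma}

\begin{proof}
Away from $E$, the first assertion follows from Lemma \ref{l:Y}. Consider a point
of $\caZ$ on $D_i$. By \eqref{e:step}, $\chi$ lies on $T_i$, and so on no other
$T_j$. At every step $j\ne i$, the function $d-a$ is then a unit, and
\eqref{e:step} determines $I_j'$ uniquely. At step $i$ we have $x=0$. The
differential of \eqref{e:step} is nonzero there, because $\chi$ is smooth and
$T_i$ is a smooth divisor. This proves the first assertion.

Over $\bbS^1$ we therefore have $\caK=\caO_\caZ$. So there $\caW$ is the Stein
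factorization of a proper map with regular source, and is normal. By flatness
over $\bbS$, this covers every point of $\caW$ of codimension at most one. Now
apply Serre's criterion.
\end{proof}

\subsection{Descent}

Let $X^\circ$ be the part of $\caM^\sharp$ over $Q_\lambda$. It is a torsor over
$Q_\lambda\cap U$ under the stabilizer group scheme. So it is smooth over $A$,
with geometrically irreducible fibers. Let $X^\sharp$ be the normalization of its
closure. By Proposition \ref{p:slice}(b),
\begin{equation}\label{e:product}
X^\sharp\text{ is open in }\widetilde X_\lambda\times\mathbb A^{(M-1)n^2}
\text{ and contains }\widetilde X_\lambda\times\{0\}.
\end{equation}

Let $S_\lambda\subset S_n$ be the Young subgroup determined by the partial flag
of a point of $Q_\lambda$. The characteristic polynomials of $h$ on the graded
pieces of this flag give a map $X^\circ\to T/S_\lambda$. It is smooth where $h$
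is cyclic on every piece, hence outside codimension two. As $T/S_\lambda$ is
finite over $\bbS$, the map extends to $X^\sharp$. Put
\[
X'=X^\sharp\times_{T/S_\lambda}T.
\]
This is finite and faithfully flat over $X^\sharp$.

\begin{prop}\label{p:descent}
We have $\caW\simeq X'$, and $X^\circ$ is dense in every fiber of $X^\sharp$ over
$A$.
\end{prop}

\begin{proof}
Let $\bbS^0$ be the complement in $\bbS$ of the discriminant and of the images of
the $T_i$. Over $\bbS^0$, the scheme $\caZ$ misses $E$. By Lemma \ref{l:Y}, a
point of $\caZ$ is then a point of $X^\circ$ together with an ordering of the
eigenvalues on each graded piece. So $\caW$ and
$X^\circ\times_{T/S_\lambda}T$ agree over $\bbS^0$. Since $\caW$ is flat over
$\bbS$, this open set is dense in $\caW$ and in each of its fibers over $A$. It
is also dense in $X'$, which is flat and generically \'etale over $X^\sharp$.
By Lemma \ref{l:normal}, $\caW$ is therefore the normalization of $X'$. The
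density assertion follows.

It remains to show that $X'$ is normal. It satisfies Serre's condition $S_2$,
being finite and flat over a normal scheme. Let $x\in X'$ have codimension one.
If $X'\to X^\sharp$ is \'etale at $x$, then $x$ is a regular point.

Otherwise $\chi_u=\chi_v$ at $x$, for some $u\ne v$. A point of $\caW$ above $x$
has codimension at most one. By flatness, so does its image in $\bbS$. Hence
$\chi(x)$ is the generic point of the divisor $\chi_u=\chi_v$, and lies on no
$T_i$. Over $\bbS^1$ the map $\caZ\to\caW$ is surjective, so $x$ lifts to $\caZ$.
By \eqref{e:step}, the lift is not on $E$. Thus $x$ lies over $X^\circ$. There
$X'\to T$ is smooth outside codimension two, so $x$ is again regular.
\end{proof}

\begin{theorem}\label{t:main}
Let $n,q\ge2$, and let $A$ be a Dedekind domain or field of characteristic zero
in which $q$ is invertible.
\begin{enumerate}
\item[(a)] For every partition $\lambda$ of $n$, the normalization
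$\widetilde X_\lambda$ is Cohen--Macaulay. Its fibers over $A$ are
Cohen--Macaulay and geometrically integral.
\item[(b)] The unipotent coherent Springer complex $\caS$ is concentrated in
degree zero. It is a self-dual maximal Cohen--Macaulay sheaf on $\caM$, flat over
$A$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Propositions \ref{p:cm} and \ref{p:descent}, $X'$ is Cohen--Macaulay. This
property descends along the faithfully flat maps
$X'\to X^\sharp\to\widetilde X_\lambda$. These schemes are flat over $A$, so
their fibers are Cohen--Macaulay too. Each fiber of $X^\sharp$ has a dense open
subset that is smooth and geometrically irreducible. It is therefore
geometrically integral. Now (a) follows from \eqref{e:product}.

For (b), take $Y=Y_\Spr$ and $\Gamma=Gf$. The element $\Phi f$ acts on the
Springer resolution by applying $\Phi$ to the flag and sending $N$ to the matrix
$N'$ with $f(N')=\Phi N\Phi^{-1}$. The derived fixed locus of this family is
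the derived scheme that defines $\caS$. So $\caF=\caS$, and Proposition
\ref{p:cm} applies. Recall that $\caM$ has dimension $n^2$. Self-duality is
\eqref{e:dual} with $E=0$.
\end{proof}

Every component of $\caM$ is, after enlarging $A$, the closure $X_\tau$ of the
locus in the generic fiber where $\Sigma$ lies in a conjugacy class $\tau$
stable under $q$th powers; see \cite[Section 1]{FS}.

\begin{cor}\label{c:types}
Suppose that the eigenvalues of $\tau$ lie in $A$, and that any two distinct ones
differ by a unit. Then the normalization of $X_\tau$ is Cohen--Macaulay. In
particular, over an algebraically closed field of characteristic zero, this holds
for every component of $\caM$.
\end{cor}

\begin{proof}
On $X_\tau$, the generalized eigenspaces $V_\zeta$ of $\Sigma$ are vector bundles,
and $\Phi$ maps $V_{\zeta^q}$ onto $V_\zeta$. Choose one $\zeta$ in each cycle,
and let $e$ be the length of that cycle. The pair $(\Phi^e,\zeta^{-1}\Sigma)$ on
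$V_\zeta$ is a unipotent parameter for $q^e$. Together with the decomposition and
the $e-1$ remaining isomorphisms in each cycle, these pairs determine
$(\Phi,\Sigma)$. So $X_\tau$ is locally the product of a smooth scheme and
schemes of the form $X_\lambda$. (In rank one, $X_{(1)}=\mathbb G_m$.) By Theorem
\ref{t:main}(a), the product of the $\widetilde X_\lambda$ is flat and
Cohen--Macaulay, with normal generic fiber and reduced special fibers. It is
therefore normal, and so is the normalization of the product.
\end{proof}

\begin{remark}\label{r:limits}
Theorem \ref{t:main} does not say when $X_\lambda$ is already normal. Nor do we
treat the integral components on which two distinct eigenvalues of $\Sigma$
become congruent modulo $\ell$. If both carry monodromy, our method would call
for a word with two marked intervals, and Proposition \ref{p:van} fails in that
generality. For the word $(j,j)$ with $E=D_1+D_2$, the bundle $\caO(-E)$ has
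degree $-2$ on the fibers of $\pi$, so $R^1\pi_*\caO(-E)\ne0$.
\end{remark}

\begin{thebibliography}{AMPW}

\bibitem[AMPW]{AMPW} D.~Arapura, K.~Matsuki, D.~Patel, J.~W{\l}odarczyk,
\emph{A Kawamata--Viehweg type formulation of the logarithmic Akizuki--Nakano
vanishing theorem}, arXiv:1806.01137.

\bibitem[BT]{BT} L.~Barchini, P.~E.~Trapa, \emph{A note on the orbits of a
symmetric subgroup in the flag variety}, arXiv:2402.17952.

\bibitem[Be]{Be} R.~Bellovin, \emph{Generic smoothness for $G$-valued potentially
semi-stable deformation rings}, arXiv:1403.1411.

\bibitem[BCHN]{BCHN} D.~Ben-Zvi, H.~Chen, D.~Helm, D.~Nadler, \emph{Coherent
Springer theory and the categorical Deligne--Langlands correspondence}, Invent.
Math. \textbf{235} (2024).

\bibitem[BR]{BR} R.~Bezrukavnikov, S.~Riche, \emph{Affine braid group actions on
derived categories of Springer resolutions}, Ann. Sci. \'Ec. Norm. Sup\'er.
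\textbf{45} (2012).

\bibitem[BHS]{BHS} C.~Breuil, E.~Hellmann, B.~Schraen, \emph{A local model for
the trianguline variety and applications}, Publ. Math. IH\'ES \textbf{130}
(2019).

\bibitem[BK]{BK} M.~Brion, S.~Kumar, \emph{Frobenius splitting methods in
geometry and representation theory}, Birkh\"auser, 2005.

\bibitem[DHKM]{DHKM} J.-F.~Dat, D.~Helm, R.~Kurinczuk, G.~Moss, \emph{Moduli of
Langlands parameters}, arXiv:2009.06708.

\bibitem[Fa]{Fa} G.~Faltings, \emph{Algebraic loop groups and moduli spaces of
bundles}, J. Eur. Math. Soc. \textbf{5} (2003).

\bibitem[Fu]{Fu} D.~Funck, \emph{The geometry of the unipotent component of the
moduli space of Weil--Deligne representations}, arXiv:2302.07789.

\bibitem[FS]{FS} D.~Funck, J.~Shotton, \emph{Singularities of Steinberg
deformation rings}, arXiv:2409.17812.

\bibitem[Gi]{Gi} V.~Ginzburg, \emph{Isospectral commuting variety, the
Harish-Chandra $D$-module, and principal nilpotent pairs}, Duke Math. J.
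\textbf{161} (2012).

\bibitem[Ha]{Ha} N.~Hara, \emph{A characterization of rational singularities in
terms of injectivity of Frobenius maps}, Amer. J. Math. \textbf{120} (1998).

\bibitem[He]{He} E.~Hellmann, \emph{On the derived category of the
Iwahori--Hecke algebra}, Compos. Math. \textbf{159} (2023).

\bibitem[IY]{IY} R.~Ishizuka, S.~Yoshikawa, \emph{Hodge--Tate splitting and
Akizuki--Nakano vanishing in positive characteristic}, arXiv:2609.00567.

\bibitem[KS]{KS} K.~Kato, T.~Saito, \emph{Ramification theory for varieties over
a perfect field}, Ann. of Math. \textbf{168} (2008).

\bibitem[Ka]{Ka} S.~Kato, \emph{A geometric realization of Catalan functions},
arXiv:2301.00862.

\bibitem[Lu]{Lu} G.~Lusztig, \emph{Green polynomials and singularities of
unipotent classes}, Adv. Math. \textbf{42} (1981).

\bibitem[PS]{PS} C.~Peskine, L.~Szpiro, \emph{Dimension projective finie et
cohomologie locale}, Publ. Math. IH\'ES \textbf{42} (1973).

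\bibitem[Pe]{Pe} A.~Petrov, \emph{Decomposition of de Rham complex for
quasi-$F$-split varieties}, arXiv:2502.13356.

\bibitem[Pr]{Pr} O.~Propp, Ph.D. thesis, Massachusetts Institute of Technology,
2023.

\bibitem[Sh]{Sh} J.~Shotton, \emph{Local deformation rings for $\GL_2$ and a
Breuil--M\'ezard conjecture when $l\ne p$}, Algebra Number Theory \textbf{10}
(2016).

\bibitem[Zh]{Zh} X.~Zhu, \emph{Coherent sheaves on the stack of Langlands
parameters}, arXiv:2008.02998.

\bibitem[Zh2]{Zh2} X.~Zhu, \emph{Tame categorical local Langlands
correspondence}, preprint, 2025.

\end{thebibliography}

\end{document}
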